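\documentclass[a4paper,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}

\theoremstyle{plain}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lemma}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{cor}[teo]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[teo]{Remark}
\numberwithin{equation}{section}

\def\Ric{{\mathrm{Ric}}}
\def\EE{{\mathbb E}}
\def\PP{{\mathbb P}}
\def\mm{{\mathfrak m}}
\def\FF{{\mathcal F}}
\def\eps{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Fr}{Fr}

\title[Fundamental Groups and the Bakry--\'Emery Tensor]{Fundamental Groups and the Bakry--\'Emery Tensor with Arbitrary Potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that if a closed $n$--manifold satisfies $\diam^2\cdot(\Ric+\nabla^2f)\geq-\eps(n)g$ for some smooth function $f$, then its fundamental group is generated by $C(n)$ elements and has a nilpotent subgroup whose index and class are at most $C(n)$. No bound on $f$ or on its derivatives is assumed. This extends a theorem of Kapovitch and Wilking to a setting without volume comparison. It applies, with the same constants, to quasi--Einstein manifolds and to bases of nonnegatively Ricci curved warped products with fibers of any dimension.
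\end{abstract}

\maketitle

\section{Introduction}

Let $(M^n,g)$ be a closed connected Riemannian manifold and let $f$ be a smooth function on $M$. The Bakry--\'Emery tensor of $(M,g,f)$ is $\Ric_f=\Ric+\nabla^2f$, and the triple is called quasi--Einstein when
\begin{equation}\label{qem}
\Ric_f-\mu\,df\otimes df=\lambda g
\end{equation}
for two constants $\mu$ and $\lambda$. The value $\mu=0$ gives gradient Ricci solitons, and $\mu=1/m$ gives the bases of Einstein warped products with $m$--dimensional fibers (see~\cite{CSW}).

Catino, Mantegazza, Mazzieri and Rimoldi~\cite{CMMR} determined the local structure of the locally conformally flat solutions of~\eqref{qem}, for all $\mu$ at once. If $\mu\geq0$ and $\lambda>0$, the topology of a closed solution of this kind is also controlled independently of $\mu$ and $f$. Its fundamental group is finite, so it embeds in $O(n+1)$ by Kuiper's theorem, and so it has an abelian subgroup of index at most $C(n)$ by Jordan's theorem. Without conformal flatness there are many more solutions (see for instance~\cite{LPP,BW}) and no classification is in sight. We ask how much of this uniform topological control survives.

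For constant $f$ there is a complete theory. Gromov conjectured that a manifold of almost nonnegative Ricci curvature has a virtually nilpotent fundamental group. After the work of Fukaya--Yamaguchi~\cite{FY} and Cheeger--Colding~\cite{CC}, Kapovitch and Wilking~\cite{KW} proved that the index of the nilpotent subgroup and the number of generators are bounded in terms of $n$ alone. This is a strong restriction even on finite groups.

For general $f$ much less was known. If $M$ is closed, then $\pi_1(M)$ is virtually abelian when $\Ric_f\geq0$ and finite when $\Ric_f>0$ (see~\cite{Lich,Lott}), but these results exclude no finite group. The comparison theorems of Wei and Wylie~\cite{WW} require a bound on $f$ or on $\nabla f$, and Jaramillo~\cite{Jar} extended the results of~\cite{KW} under bounds of this type. Deng, Santos-Rodr\'iguez, Zamora and Zhao~\cite{DSZZ} extended them to $\mathrm{RCD}(K,N)$ spaces. Their theorem covers lower bounds on the left hand side of~\eqref{qem} for $\mu>0$, with constants that depend on $N=n+1/\mu$. A lower bound on $\Ric_f$ alone corresponds to $N=\infty$. In that case the Bishop--Gromov inequality, the splitting theorem and the local Margulis lemma all fail (see Remark~\ref{local} for the last one).

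\medskip

We show that the global theorem holds nevertheless.

\begin{teo}\label{main}
For every $n$ there are positive constants $\eps(n)$ and $C(n)$ with the following property. Let $(M^n,g)$ be a closed connected Riemannian manifold such that
$$
\diam(M,g)^2\,\big(\Ric+\nabla^2f\big)\geq-\eps(n)\,g
$$
for some smooth function $f$. Then
\begin{enumerate}
\item[(i)] $\pi_1(M)$ is generated by at most $C(n)$ elements;
\item[(ii)] $\pi_1(M)$ has a nilpotent subgroup of index at most $C(n)$ and of nilpotency class at most $C(n)$.
\end{enumerate}
\end{teo}

\begin{cor}\label{cor}
Conclusions {\rm(i)} and {\rm(ii)} hold for a closed connected manifold $M^n$ in each of the following cases:
\begin{enumerate}
\item[(a)] $M$ carries a solution of~\eqref{qem} with $\mu\geq0$ and $\lambda\geq0$;
\item[(b)] $M$ is the base of a warped product with $\Ric\geq0$ and with fiber of any dimension;
\item[(c)] $M$ is the quotient of a closed manifold with $\Ric\geq0$, of any dimension, by a free isometric action of a compact connected Lie group.
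\end{enumerate}
Moreover, for every $n\geq4$ there are closed $n$--manifolds with finite fundamental group and positive scalar curvature that admit no pair $(g,f)$ with $\Ric_f\geq0$.
\end{cor}

\begin{rem}
To our knowledge, even the virtual nilpotency of $\pi_1(M)$ is new under the hypothesis of Theorem~\ref{main}, and the uniform bounds are new already for $\Ric_f>0$. ``Nilpotent'' cannot be replaced by ``abelian''. Nilmanifolds show this, and so do the examples with $\Ric>0$ of Bru\`e, Naber and Semola~\cite{BNS}.
\end{rem}

\begin{rem}
The proof uses no limit spaces, so for constant $f$ it gives a proof of (i) and (ii) that is independent of Cheeger--Colding theory. We attach to the heat kernel a quadratic form at each scale, and we show that forms attached to distant scales are almost orthogonal. Since they live on $n$--dimensional tangent spaces, only boundedly many scales can matter.

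Several ideas come from earlier work. Bamler~\cite{Bam} obtained dimensional heat kernel estimates by tracing a dimension--free gradient bound. The entropy of Brownian motion on a covering was studied by Kaimanovich~\cite{Kai}. Estimate~\eqref{diag} is a relative of the commutator estimates in~\cite{AT,BS}. The plan of proving nilpotency by bounding the conjugacy classes of short loops is that of~\cite{FY,KW}. Breuillard, Green and Tao~\cite{BGT} deduced virtual nilpotency from their structure theorem for approximate groups, and we use that theorem in the same way; our constants are therefore not effective. Finally, as in~\cite{MT,CPS}, we use the classification of finite simple groups to pass from abelian sections to the whole group.
\end{rem}

\section{Proof of Theorem~\ref{main}}

After rescaling, it is enough to prove the theorem when $\Ric_f\geq-g$ and the diameter is smaller than a constant depending on $n$.

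\medskip

{\em From now on, $(X^n,g,f)$ is a connected Riemannian covering of a closed weighted manifold, and $\Ric_f\geq-g$. Groups act freely, by isometries preserving $f$. All times lie in $(0,1]$. The letters $c$ and $C$ denote positive constants depending only on $n$.}

\medskip

Put $d\mm=e^{-f}d\mathrm{vol}$, $\Delta_f=\Delta-\nabla f\cdot\nabla$ and $P_t=e^{t\Delta_f}$. The kernel $K_t(x,y)$ of $P_t$ with respect to $\mm$ is smooth, positive and symmetric, and it has total mass one. Define
$$
\xi_t(x,y)=d_x\log K_t(x,y),\qquad I_t(x)=\int_X\xi_t\otimes\xi_t\,K_t(x,y)\,d\mm(y)\,.
$$
The quadratic form $I_t$ is the Fisher information of the heat kernel.

Let $\Gamma$ be a discrete group acting properly on $X$ with compact quotient. We write $(x_t)$ for the diffusion with transition kernel $K_t$, where $x_0$ is distributed according to the normalized measure $\mm$ on a fundamental domain. We write $\PP$ and $\EE$ for probability and expectation, and we apply them only to quantities invariant under the diagonal action of $\Gamma$. On such quantities the process is stationary and reversible. When $X$ is closed we distribute $x_0$ over all of $X$, and no invariance is needed. For a function $\varphi$ of one point, $\EE\varphi=\EE\varphi(x_0)$ is its average. When $X$ is not compact, the differentiations and integrations by parts below are justified by the Gaussian bounds available in bounded geometry; the constants in those bounds play no role.

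\begin{lemma}\label{basic}
The following estimates hold:
\begin{gather}
I_t\leq\Big(1+\frac1{2t}\Big)g\leq\frac2t\,g,\qquad \int_X|\xi_t|^4K_t(x,y)\,d\mm(y)\leq\frac C{t^2},\label{fisher}\\
|\nabla P_t\varphi|\leq e^tP_t|\nabla\varphi|,\qquad|\nabla P_t\varphi|^2\leq\frac2t\,P_t(\varphi^2),\label{grad}\\
\int_XK_t(x,y)\log\frac{K_t(x,y)}{K_t(x',y)}\,d\mm(y)\leq\frac{d(x,x')^2}t,\label{harnack}\\
\EE\,d(x_0,x_t)\leq C\sqrt t.\label{speed}
\end{gather}
\end{lemma}

\begin{proof}
Put $a=1-e^{-2t}$, so that $1/a\leq1+1/(2t)$. The condition $\Ric_f\geq-g$ implies the first inequality in~\eqref{grad} and the following ones, where $\varphi>0$ in the last two (see~\cite[Sections 3.2, 4.7, 5.5 and 5.6]{BGL}):
\begin{gather*}
a|\nabla P_t\varphi|^2\leq P_t(\varphi^2)-(P_t\varphi)^2,\qquad
\frac a2\,\frac{|\nabla P_t\varphi|^2}{P_t\varphi}\leq P_t(\varphi\log\varphi)-P_t\varphi\log P_t\varphi,\\
P_t(\log\varphi)(x)\leq\log P_t\varphi(x')+\frac{d(x,x')^2}{2a}\,.
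\end{gather*}
We have $d(P_t\varphi)=\int\varphi\,\xi_tK_t\,d\mm$. Hence the first of these three inequalities gives the rest of~\eqref{grad} and, by duality, the bound on $I_t$. By the duality between entropy and exponential moments, the second gives $\int e^{\theta\xi_t(e)}K_t\,d\mm\leq e^{\theta^2/(2a)}$ for every unit vector $e$ and every real $\theta$. The fourth moment bound follows. The third, applied to truncations of $K_t(x,\cdot)/K_t(x',\cdot)$, gives~\eqref{harnack}. Finally, integrating by parts and using the symmetry of $K_t$, we get
$$
\frac d{dt}\,\EE\,d(x_0,x_t)\leq\EE|\xi_t(x_t,x_0)|\leq(\EE\tr I_t)^{1/2}\leq\sqrt{2n/t}\,,
$$
which proves~\eqref{speed}.
\end{proof}

The heat kernel of $X/\Gamma$ is $\overline K_t(x,y)=\sum_{\gamma\in\Gamma}K_t(x,\gamma y)$. We denote its Fisher information by $\overline I_t$, and we set
$$
\nu_t=K_t/\overline K_t,\qquad h(t)=-\EE\log\nu_t(x_0,x_t)\,.
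$$
Given $x_0=x$ and the orbit $\Gamma x_t$, the probability that $x_t$ is a particular point $y$ of that orbit is $\nu_t(x,y)$. Under this conditioning $\xi_t$ has mean $d_x\log\overline K_t$. Therefore $I_t-\overline I_t$ is the averaged conditional covariance of $\xi_t$, and in particular it is nonnegative. The entropies of $K_t(x,\cdot)$ and $\overline K_t(x,\cdot)$ can be differentiated in time, and the symmetry of the kernels then gives
\begin{equation}\label{entropy}
h'(t)=\EE\tr(I_t-\overline I_t)\leq2n/t\,.
\end{equation}
For $t\leq T$, the random variable $Z_{t,T}=\nu_t(x_0,x_t)/\nu_T(x_0,x_T)$ satisfies
\begin{equation}\label{ratio}
\EE\log Z_{t,T}=h(T)-h(t),\qquad\EE\,Z_{t,T}^{-1}=1\,.
\end{equation}
To see the second identity, condition on $x_t$, $x_T$ and the orbit $\Gamma x_0$. Then $x_0$ has law $\nu_t(\cdot,x_t)$ on its orbit, and $\nu_T(\cdot,x_T)$ sums to one there. We will also use that, for any positive random variable $Z$,
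\begin{equation}\label{logplus}
\EE\,Z^{-1}\leq1\quad\text{implies}\quad\EE\log^+Z\leq\EE\log Z+1\,.
\end{equation}

The next lemma replaces volume comparison. Let $\Gamma_r(x)=\{\gamma\in\Gamma:d(x,\gamma x)\leq r\}$ and $N_r(x)=|\Gamma_r(x)|$.

\begin{lemma}\label{count}
For $t\leq T$, $R>1$ and $r,\delta>0$ we have
\begin{align}
\PP\big(N_{\sqrt T}(x_0)\,\nu_t(x_0,x_t)>R\big)&\leq C\,\frac{1+\log(T/t)}{\log R},\label{upper}\\
\PP\big(N_r(x_0)\,\nu_t(x_0,x_t)<\delta\big)&\leq\delta+C\sqrt t/r.\label{lower}
\end{align}
Consequently, for every $r\leq1/5$ there is a point $x$ such that $N_{5r}(x)\leq CN_r(x)$.
\end{lemma}

\begin{proof}
Inequality~\eqref{upper}: let $Z'$ be the quotient of $K_T(x_0,x_T)$ by the average of $K_T(\gamma x_0,x_T)$ over $\gamma\in\Gamma_{\sqrt T}(x_0)$. Then $\EE(1/Z')=1$. Also $\EE\log Z'\leq1$, by~\eqref{harnack} and the concavity of the logarithm. Since $N_{\sqrt T}(x_0)\,\nu_T(x_0,x_T)\leq Z'$, we have $N_{\sqrt T}(x_0)\,\nu_t(x_0,x_t)\leq Z'Z_{t,T}$. We conclude by~\eqref{entropy}, \eqref{ratio}, \eqref{logplus} and Markov's inequality.

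\medskip

\noindent Inequality~\eqref{lower}: by~\eqref{speed}, we have $d(x_0,x_t)>r/2$ with probability at most $C\sqrt t/r$. An orbit has at most $N_r(x_0)$ points within distance $r/2$ of $x_0$. Those among them with $\nu_t<\delta/N_r(x_0)$ have total conditional probability at most $\delta$.

\medskip

For the last statement take $T=25r^2$, $\delta=1/4$ and $t=cr^2$ with $c$ small, and then take $R$ large. The two probabilities add up to less than one, so $N_{5r}\leq4RN_r$ at some point.
\end{proof}

\medskip

{\em Until the end of the proof of Proposition~\ref{abelian}, the manifold $X$ is closed.}

\medskip

For a smooth function $u$ on $X$ put $[u]^2=\EE\big((\Delta_fu)^2+|\nabla u|^2\big)$. Let $D_u=\nabla u(x)\cdot\nabla_x+\nabla u(y)\cdot\nabla_y$, acting on functions of $(x,y)$. The point of the next lemma is that its bounds do not depend on $t$.

\begin{lemma}\label{cramer}
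For every smooth function $u$,
\begin{equation}\label{diag}
\EE\big((D_u\log K_t)(x_0,x_t)\big)^2\leq4[u]^2\,.
\end{equation}
If $u$ is $\Gamma$--invariant, then also
\begin{equation}\label{vertical}
\EE\,(I_t-\overline I_t)(\nabla u,\nabla u)\leq[u]^2\,.
\end{equation}
\end{lemma}

\begin{proof}
Let $\rho(x,y)=\xi_t(x,y)(\nabla u(x))-\frac1{2t}\big(u(y)-u(x)\big)$. Expanding the square, we get
$$
\EE\,\rho(x_0,x_t)^2=\EE\,I_t(\nabla u,\nabla u)-\frac1t\,\EE\big(\nabla u\cdot\nabla P_tu\big)+\frac1{2t^2}\,\EE\big(u(u-P_tu)\big)\,.
$$
We bound the first term by~\eqref{fisher} and expand $u$ in eigenfunctions of $-\Delta_f$. An eigenvalue $\sigma$ contributes the factor
$$
\sigma+\frac\sigma{2t}-\frac{\sigma e^{-\sigma t}}t+\frac{1-e^{-\sigma t}}{2t^2}\leq\sigma+\frac{\sigma(1-e^{-\sigma t})}t\leq\sigma+\sigma^2\,.
$$
Thus $\EE\rho^2\leq[u]^2$. Now~\eqref{diag} follows from the identity $D_u\log K_t=\rho(x,y)+\rho(y,x)$. If $u$ is invariant, then $u(y)-u(x)$ depends only on $x$ and $\Gamma y$. The conditional variance of $\xi_t(\nabla u)$ therefore equals that of $\rho$, which gives~\eqref{vertical}.
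\end{proof}

Let $\Omega$ be a finite set with the counting measure, or a closed weighted manifold. Let $q(x,\omega)$ be a smooth positive function on $X\times\Omega$ such that $\int_\Omega q(x,\cdot)=1$ for all $x$. Its Fisher information is the quadratic form
$$
\FF(q)=\int_\Omega\frac{dq\otimes dq}q\,,
$$
where $d$ acts on the variable $x$, as does $P_t$ below. The form $d\log P_tq(x,\omega)$ is the mean of $\xi_t(x,\cdot)$ for the probability measure proportional to $K_t(x,\cdot)\,q(\cdot,\omega)\,\mm$. Jensen's inequality and~\eqref{fisher} therefore give
\begin{equation}\label{jensen}
t\,\FF(P_tq)\leq2g,\qquad\int_\Omega|\nabla\log P_tq|^4\,P_tq\leq C/t^2\,.
\end{equation}
We can now prove the almost orthogonality of distant scales.

\begin{lemma}\label{orth}
Let $t\leq T$, and let $B$ be a continuous field of quadratic forms on $X$ such that
$$
0\leq B\leq2g,\qquad\EE\,B(\nabla u,\nabla u)\leq100\,t\,[u]^2\quad\text{for all smooth }u\,.
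$$
For $q$ as above put $F_T=T\FF(P_Tq)$. Then
$$
\EE\langle B,F_T\rangle\leq C\sqrt{t/T}\,\big(\EE\tr B+\EE\tr F_{T/2}\big)\,.
$$
\end{lemma}

\begin{proof}
Put $w=P_Tq$, $w'=P_{T/2}q$ and $z=\sqrt w$, and let $\|\cdot\|$ denote the norm of $L^2(\Omega)$. Then $F_T=4T\int_\Omega dz\otimes dz$, and
$$
\Delta_fz=z_1+z_2,\qquad z_1=\frac{\Delta_fw}{2\sqrt w},\qquad z_2=-\frac{|\nabla w|^2}{4w^{3/2}}\,.
$$
By~\eqref{jensen}, $\|z_2\|^2\leq C/T^2$ at every point. To estimate $z_1$, write $\Delta_fw(x)=-\int\nabla_yK_{T/2}(x,y)\cdot\nabla w'(y)\,d\mm(y)$. The Cauchy--Schwarz inequality gives
$$
\frac{(\Delta_fw)^2}w(x)\leq\int_X\frac{\big(\xi_{T/2}(y,x)(\nabla w'(y))\big)^2}{w'(y)}\,K_{T/2}(x,y)\,d\mm(y)\,.
$$
Integrating in $x$ and $\omega$ and using~\eqref{fisher}, we get $\EE\|z_1\|^2\leq CT^{-2}\,\EE\tr F_{T/2}$. We also have $\EE\tr F_T\leq C\,\EE\tr F_{T/2}$, by the first inequality in~\eqref{grad} and the Cauchy--Schwarz inequality.

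Let $r=\sqrt{tT}$, and split $z=P_rz+\zeta$. Since $(\sigma+\sigma^2)e^{-2\sigma r}\leq2\sigma/r$ for $\sigma\geq0$, the hypothesis on $B$ gives
$$
T\,\EE\int_\Omega B(\nabla P_rz,\nabla P_rz)\leq\frac{CtT}r\,\EE\|\nabla z\|^2\leq\frac{Ct}r\,\EE\tr F_{T/2}\,.
$$
The other part is $\zeta=-\int_0^rP_s\Delta_fz\,ds$. The second inequality in~\eqref{grad} gives the pointwise bound
$$
\|\nabla\zeta\|^2\leq C\sqrt r\int_0^rP_s\big(\|\Delta_fz\|^2\big)\frac{ds}{\sqrt s}\leq C\sqrt r\int_0^r\Big(P_s\big(\|z_1\|^2\big)+\frac1{T^2}\Big)\frac{ds}{\sqrt s}\,.
$$
We multiply by $T\tr B$ and average, using $\tr B\leq2n$ in the term that contains $z_1$. This yields
$$
T\,\EE\int_\Omega B(\nabla\zeta,\nabla\zeta)\leq\frac{Cr}T\,\big(\EE\tr F_{T/2}+\EE\tr B\big)\,.
$$
The lemma follows, because $t/r=r/T=\sqrt{t/T}$.
\end{proof}

Now let a finite group $G$ act on $X$, and let $V$ be a normal subgroup of $G$. We use the notation $\overline K_t$, $\nu_t$, $N_r$ for the covering $X\to X/V$. Fix a time $\tau$ and define, for $s\in V$,
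\begin{equation}\label{loops}
p_s(x)=\int_X\frac{K_\tau(x,y)\,K_\tau(x,sy)}{\overline K_\tau(x,y)}\,d\mm(y)\,.
\end{equation}
The integrand is the law of a pair $(y,s)$ in which both $y$ and $sy$ have law $K_\tau(x,\cdot)\,\mm$. So $p(x)$ is a probability distribution on $V$, which describes the loops of length about $\sqrt\tau$ near $x$. For $\gamma\in G$ we have
\begin{equation}\label{equiv}
p_s(\gamma x)=p_{\gamma^{-1}s\gamma}(x)\,.
\end{equation}
The next lemma says that averaging $p$ over a region of unit size increases its entropy by a bounded amount, however small $\tau$ is.

\begin{lemma}\label{info}
If $V$ is abelian, then
$$
J=\EE\sum_{s\in V}\big(p_s\log p_s-P_1p_s\log P_1p_s\big)\leq C\,.
$$
\end{lemma}

\begin{proof}
By~\eqref{equiv}, each $p_s$ is a function on $X/V$. Let $u$ be $V$--invariant. For any smooth positive function $a(x,y)$, an integration by parts gives
$$
\nabla u(x)\cdot\nabla_x\int_Xa\,d\mm(y)=\int_X\big(D_u\log a+\Delta_fu(y)\big)\,a\,d\mm(y)\,.
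$$
First take for $a$ the integrand in~\eqref{loops}. Since $u$ is invariant,
$$
D_u\log a=(D_u\log K_\tau)(x,y)+(D_u\log K_\tau)(x,sy)-(D_u\log\overline K_\tau)(x,y)\,.
$$
By~\eqref{diag}, applied on $X$ and on $X/V$, each of these three terms has $L^2$ norm at most $2[u]$ for the joint law of $(x,y,s)$. The Cauchy--Schwarz inequality then gives $\EE\,\FF(p)(\nabla u,\nabla u)\leq49[u]^2$. Next take $a=K_t(x,y)\,p_s(y)$. The same argument gives
$$
\EE\,\FF(P_tp)(\nabla u,\nabla u)\leq(2+7+1)^2[u]^2=100[u]^2\,.
$$
Together with~\eqref{jensen}, this shows that $F_t=t\FF(P_tp)$ satisfies the hypotheses on $B$ in Lemma~\ref{orth}, on the manifold $X/V$.

Put $e(t)=\EE\tr F_t$ and $W=\int_0^1F_t\,dt/t$. Differentiating the entropy of $P_tp$ in time, we find $J=\int_0^1e(t)\,dt/t=\EE\tr W$. Since $W$ is a quadratic form in $n$ variables, $(\tr W)^2\leq n|W|^2$. Therefore
\begin{align*}
J^2&\leq2n\int_0^1\!\!\int_0^T\EE\langle F_t,F_T\rangle\,\frac{dt}t\,\frac{dT}T\\
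&\leq C\int_0^1\!\!\int_0^T\sqrt{t/T}\,\big(e(t)+e(T/2)\big)\,\frac{dt}t\,\frac{dT}T\leq CJ\,.
\end{align*}
As $J$ is finite, the lemma follows.
\end{proof}

Let $\Phi(t)=\EE\,\nu_t(x_0,x_t)$. This is the probability that the loop drawn according to~\eqref{loops}, with $\tau=t$, is trivial. We show next that nontrivial loops appear within a bounded range of scales.

\begin{lemma}\label{growth}
The function $\Phi$ is continuous and nonincreasing, and $\Phi(t)\to1$ as $t\to0$. Moreover:
\begin{enumerate}
\item[(i)] if some $s\in V\setminus\{1\}$ satisfies $d(x,sx)\leq\eps$ for all $x$, then $\Phi(t)\leq\frac12+\eps/\sqrt t$;
\item[(ii)] if $\diam(X/G)\leq1/4$, $t\leq1/2$ and $\Phi(t)\geq0.7$, then $\Phi(t)-\Phi(2t)\geq c\,\big(1-\Phi(t)\big)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Y_t(x,y)=\sum_{v\in V}\nu_t(x,vy)^2$. This function is symmetric, invariant under $V\times V$ and invariant under the diagonal action of $G$. We have $\Phi(t)=\EE\,Y_t(x_0,x_t)$.

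The function $(k_v)\mapsto\sum k_v^2/\sum k_v$ is convex on positive vectors, and the vector $k_v=K_t(vx,\cdot)$ evolves by the heat semigroup. Jensen's inequality then shows that $\Phi$ is nonincreasing. As $t\to0$, the probability that $x_t$ is the unique point of its orbit nearest to $x_0$ tends to one, by~\eqref{speed}. Hence $\Phi(t)\to1$.

\medskip

\noindent Statement (i): put $k=K_t(x,\cdot)$ and $k'=K_t(sx,\cdot)$. By~\eqref{fisher}, $\int|k-k'|\,d\mm\leq\eps\sqrt{2/t}$. The claim follows from
$$
\int_X(1-\nu_t)\,k\,d\mm\geq\int_X\frac{kk'}{k+k'}\,d\mm\geq\frac12-\frac14\int_X|k-k'|\,d\mm\,.
$$

\medskip

\noindent Statement (ii): put $\delta=\Phi(t)-\Phi(2t)$, $Y=Y_t(x_0,x_t)$ and $Y'=Y_t(x_t,x_{2t})$. Condition on $x_t=y$ and on the orbits $Vx_0=Vx$ and $Vx_{2t}=Vz$. Then $x_0=vx$ and $x_{2t}=wz$, where $v,w\in V$ are independent. Their laws $a$ and $b$ satisfy $|a|^2=Y$ and $|b|^2=Y'$ in $\ell^2(V)$. Let $Y''$ be the squared norm of the law of $v^{-1}w$. This element describes the pair $(x_0,x_{2t})$ modulo the diagonal action of $V$. If we condition only on the two orbits, the squared norm of its law is $Y_{2t}(x,z)$. Hence $\EE Y''\geq\Phi(2t)$, by Jensen's inequality.

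The law of $v^{-1}w$ is $\sum_wb(w)a_w$, where $a_w(s)=a(ws^{-1})$. Since $\max a\geq Y$, we have $|a_w-a_{w'}|^2\geq2(2Y-1)_+^2$ for $w\neq w'$. Therefore
$$
Y-Y''=\frac12\sum_{w,w'}b(w)b(w')\,|a_w-a_{w'}|^2\geq(2Y-1)_+^2\,(1-Y')\geq0\,.
$$
By symmetry $Y'\geq Y''$. Both $Y-Y''$ and $Y'-Y''$ have expectation at most $\delta$, so
\begin{equation}\label{idem}
\EE|Y-Y'|\leq2\delta,\qquad\EE\big((2Y-1)_+^2(1-Y)\big)\leq3\delta\,.
\end{equation}
In particular $\PP(0.6\leq Y\leq0.65)\leq C\delta$.

Fix a smooth nondecreasing function $\psi$ that equals $0$ on $[0,0.6]$ and $1$ on $[0.65,1]$. Put
$$
\theta=\psi\circ Y_t,\qquad\overline\theta(x)=\int_X\theta(x,y)K_t(x,y)\,d\mm(y),\qquad\theta_0=\EE\,\overline\theta\,.
$$
In the rest of the proof, expectations are taken at $(x,y)=(x_0,x_t)$. Given $x_t$, the variables $Y$ and $Y'$ are independent and have the same law. So~\eqref{idem} and the symmetry of $\theta$ give
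\begin{equation}\label{near}
\EE\big(\theta(x,y)-\overline\theta(x)\big)^2=\tfrac12\,\EE\big(\psi(Y)-\psi(Y')\big)^2\leq C\delta\,.
\end{equation}

Every nonconstant $G$--invariant eigenfunction of $-\Delta_f$ has eigenvalue at least one. Otherwise, normalize it to have sup norm one. Its oscillation is then at least one, while its gradient is at most $e\sqrt2<4$ by~\eqref{grad}, and this contradicts the diameter bound. Hence the equation $\Delta_fu=\overline\theta-\theta_0$ has a $G$--invariant solution with $[u]^2\leq2\Var\overline\theta$.

Let $\Xi=D_u\log K_t+\Delta_fu(x)+\Delta_fu(y)$. By~\eqref{diag}, $\EE\,\Xi^2\leq16[u]^2$. Integration by parts on $X\times X$ gives $\EE(\varphi\,\Xi)=-\EE\,D_u\varphi$ for every smooth $\varphi(x,y)$. Applying this to $\overline\theta(x)$ and to $\theta$, we obtain
$$
\Var\overline\theta=\EE\big(\overline\theta(x)\,\Xi\big)=\EE\big((\overline\theta(x)-\theta)\,\Xi\big)-\EE\big(\psi'(Y_t)\,D_uY_t\big)\,.
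$$
We have $|D_uY_t|\leq2\sum_v\big(\nu_t\,|D_u\log\nu_t|\big)(x,vy)$, so $\EE(D_uY_t)^2\leq C[u]^2$ by~\eqref{diag} on $X$ and on $X/V$. Also, $\psi'(Y_t)$ vanishes outside an event of probability at most $C\delta$. Together with~\eqref{near}, this gives $\Var\overline\theta\leq C\sqrt\delta\,[u]$, and so $\Var\overline\theta\leq C\delta$. It follows that
$$
\theta_0(1-\theta_0)=\Var\theta+\EE\big(\theta(1-\theta)\big)\leq C\delta\,.
$$
Since $\EE Y\geq0.7$, we have $\theta_0\geq\PP(Y\geq0.65)\geq1/7$, and thus $1-\theta_0\leq C\delta$. Using~\eqref{idem} once more, we conclude that
$$
1-\Phi(t)\leq(1-\theta_0)+\EE\big(\theta\,(1-Y)\big)\leq C\delta\,.
$$
\end{proof}

The following proposition contains all the geometric information that we need about small scales.

\begin{prop}\label{abelian}
There is $\eps_1=\eps_1(n)>0$ with the following property. Let a finite group $G$ act on $X$ with $\diam(X/G)\leq\eps_1$. Let $V$ be an abelian normal subgroup such that $d(x,vx)\leq\eps_1$ for all $x\in X$ and $v\in V$. Then there are normal subgroups
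$$
1=U_0<U_1<\dots<U_k=V
$$
of $G$, with $k\leq C$, such that each $U_j/U_{j-1}$ is generated by a set of at most $C$ elements that is invariant under conjugation by $G$.
\end{prop}

\begin{proof}
We may assume $V\neq1$. Let $L\geq4$ be a constant, which will be chosen at the end in terms of $n$. We take $\eps_1$ small in terms of $n$ and $L$, so that in particular all the times below are at most one. Inside this proof, $c$ and $C$ do not depend on $L$. By Lemma~\ref{growth} there is $\tau\leq25\eps_1^2$ with $\Phi(\tau)=0.7$. Let $p$ be the distribution~\eqref{loops} at time $L\tau$.

\medskip

{\em Claim: there is a set $S\subset V$, invariant under conjugation by $G$, whose cardinality is bounded in terms of $n$ and $L$, and such that $\EE\sum_{s\in S}p_s\geq0.95$.}

\medskip

Draw $x$ from the normalized measure $\mm$, and draw $s$ from $p(x)$. In the notation of~\eqref{loops} we have $d(x,sx)\leq d(x,y)+d(x,sy)$. So, by~\eqref{speed}, there is $T=CL\tau$ such that $d(x,sx)\leq\sqrt T$ with probability at least $0.99$.

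By Lemma~\ref{growth}(ii), $1-\Phi(2^{-i}\tau)\leq(1+c)^{-i}$. Hence there is $t=c\tau$ such that $\nu_t(x_0,x_t)\geq1/2$ with probability at least $0.995$. By~\eqref{upper}, there is then $R=R(n,L)$ such that $N_{\sqrt T}(x)\leq R$ with probability at least $0.99$. It follows that $p_s(x)\geq1/(100R)$ with probability at least $0.97$.

Now draw $x'$ from $K_1(x,\cdot)\,\mm$, independently of $s$, and put $Z=p_s(x)/P_1p_s(x')$. Then $\EE Z^{-1}=1$, and $\EE\log Z=J\leq C$ by Lemma~\ref{info}. By~\eqref{logplus}, $Z\leq C$ with probability at least $0.99$. Thus there is $\eta=\eta(n,L)>0$ such that $s$ belongs to
$$
S=\big\{s\in V:\max P_1p_s\geq\eta\big\}
$$
with probability at least $0.95$. This set is invariant under conjugation, by~\eqref{equiv}.

It remains to bound $|S|$. Fix $o\in X$. The set $S'=\{s\in V:P_1p_s(o)\geq\eta/2\}$ has at most $2/\eta$ elements. The orbit $Go$ is $\eps_1$--dense, so $G$ is generated by the elements that move $o$ by at most $3\eps_1$. The functions $P_1p_s$ are $2$--Lipschitz, by~\eqref{grad}. Therefore, by~\eqref{equiv}, every $s\in S$ has a conjugate $s'$ with $P_1p_{s'}(o)\geq\eta-2\eps_1$. For the same reason, all the conjugates of $s'$ by words of length at most $i$ lie in $S'$, as long as $(2+6i)\eps_1\leq\eta/2$. We choose $\eps_1$ so that this holds for all $i\leq2/\eta+1$. The number of these conjugates increases strictly with $i$ until they fill the conjugacy class. So the whole class lies in $S'$. Hence $S\subset S'$, and the claim is proved.

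\medskip

If $U\leq U'\leq V$ are normal in $G$, write $\Phi_{U'/U}$ for the function $\Phi$ of the covering $X/U\to X/U'$. The functions $\nu_t$ multiply under composition of coverings and take values in $[0,1]$. Hence
\begin{equation}\label{tower}
\Phi_{V/U}\leq\Phi_{U'/U}\leq\Phi_{V/U}+1-\Phi_{V/U'}\,.
\end{equation}
Suppose that $U_{j-1}\neq V$ has been defined. The action of $G/U_{j-1}$ on $X/U_{j-1}$ and the subgroup $V/U_{j-1}$ satisfy the hypotheses of the proposition. The claim then gives a time $\tau_j$ and a set $S_j$. Let $U_j/U_{j-1}$ be the group generated by $S_j$. The probability that the loop $s$ lies in this group is exactly $\Phi_{V/U_j}(L\tau_j)$, so
$$
\Phi_{V/U_{j-1}}(\tau_j)=0.7,\qquad\Phi_{V/U_j}(L\tau_j)\geq0.95\,.
$$
By~\eqref{tower}, $\Phi_{U_j/U_{j-1}}(\tau_j)\leq0.75$. In particular $U_j\neq U_{j-1}$, so the process ends with some $U_k=V$. We have to bound $k$.

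Choose $t_j\leq\tau_j$ with $\Phi_{U_j/U_{j-1}}(t_j)=0.8$. For $j\geq2$, \eqref{tower} gives $\Phi_{U_j/U_{j-1}}(L\tau_{j-1})\geq0.95$, and so $t_j\geq L\tau_{j-1}\geq Lt_{j-1}$. For the covering $X/U_{j-1}\to X/U_j$, Lemma~\ref{growth}(ii), \eqref{ratio} and Pinsker's inequality give
$$
c\leq\Phi(t_j)-\Phi(2t_j)\leq\EE\big|1-Z_{t_j,2t_j}^{-1}\big|\leq\sqrt{2\big(h(2t_j)-h(t_j)\big)}\,.
$$
Let $I^{(j)}_t$ be the Fisher information of the heat kernel of $X/U_j$. By~\eqref{entropy}, there is $T_j\in[t_j,2t_j]$ such that
$$
B_j=T_j\big(I^{(j-1)}_{T_j}-I^{(j)}_{T_j}\big)\quad\text{satisfies}\quad\EE\tr B_j\geq c\,.
$$
The form $B_j$ is $G$--invariant. By~\eqref{fisher} and~\eqref{vertical}, it satisfies the hypotheses of Lemma~\ref{orth} on $X/U_j$, with $t=T_j$.

Let $i>j$. Then $T_j\leq2T_i/L$ and $B_i\leq T_iI^{(i-1)}_{T_i}\leq T_iI^{(j)}_{T_i}$. We apply Lemma~\ref{orth} with $T=T_i/2$, taking for $q$ the heat kernel of $X/U_j$ at time $T_i/2$, so that $2F_T=T_iI^{(j)}_{T_i}$. This gives $\EE\langle B_j,B_i\rangle\leq C/\sqrt L$. Lifting all the forms to $X$, we conclude that
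$$
c^2k^2\leq\EE\Big(\tr\sum_{j=1}^kB_j\Big)^2\leq n\,\EE\Big|\sum_{j=1}^kB_j\Big|^2\leq Ck+\frac{Ck^2}{\sqrt L}\,.
$$
Choosing $L=L(n)$ large, we obtain $k\leq C$.
\end{proof}

We can now finish the proof. We use the following two results.

\begin{enumerate}
\item[(A)] (Breuillard--Green--Tao~\cite[Theorem 1.6]{BGT}.) Let $A$ be a $K$--approximate group, that is, a finite symmetric subset of a group, containing the identity, such that $A^2\subset EA$ for some symmetric set $E\subset A^3$ with $|E|\leq K$. Then there are a subgroup $\Gamma_0$, a finite normal subgroup $H$ of $\Gamma_0$ with $H\subset A^4$, and an integer $C_0$ depending only on $K$, with the following properties. The set $A$ is covered by $C_0$ left cosets of $\Gamma_0$, and $\Gamma_0/H$ is nilpotent of class at most $C_0$ and is generated by $C_0$ elements.
\item[(B)] (Guralnick~\cite{Gur}, Lucchini~\cite{Luc}.) If every Sylow subgroup of a finite group is generated by $d$ elements, then the group is generated by $d+1$ elements.
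\end{enumerate}

Let $\Ric_f\geq-g$ and $\diam M\leq\eps$, and let $\Gamma=\pi_1(M)$ act on the universal cover $\widetilde M$. Fix $r\leq1/5$, to be chosen small in terms of $n$. By Lemma~\ref{count} there is $x\in\widetilde M$ such that $A=\Gamma_r(x)$ satisfies $|A^5|\leq C|A|$. Take a maximal family of disjoint translates $\gamma A$ with $\gamma\in A^4$. It has at most $C$ members, and the corresponding sets $\gamma A^2$ cover $A^4$. So $A^2$ is a $2C$--approximate group. Applying (A) to $A^2$, we obtain $\Gamma_0$, $H\subset A^8$ and $C_0=C_0(n)$.

We set $\eps=r/(3C_0)$. The set $\Sigma=\Gamma_{3\eps}(x)$ generates $\Gamma$, and $\Sigma^{C_0}\subset A$. The number of left cosets of a subgroup that meet $\Sigma^i$ increases strictly with $i$ until all cosets are met. Hence $[\Gamma:\Gamma_0]\leq C_0$. The same observation shows that the orbit of $x$ under any subgroup of index at most $l$ is $3l\eps$--dense. In particular $\Gamma_0x$ is $r$--dense. Since $H$ is normal in $\Gamma_0$ and moves $x$ by at most $8r$, it moves every point of $\widetilde M$ by at most $10r$.

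The centralizer of $H$ in $\Gamma_0$ has finite index, and it is finitely generated and nilpotent. So $\Gamma_0$ is residually finite, and it has a normal subgroup $\Gamma_1$ of finite index with $\Gamma_1\cap H=1$. We deduce the following statement.

\medskip

$(\ast)$ {\em Let $G\leq\Gamma_0$ satisfy $[\Gamma_0:GH]\leq l$, where $12lr\leq\eps_1$. Let $H_2\leq H_1$ be normal subgroups of $G$ contained in $H$, with $V=H_1/H_2$ abelian. Then $V$ is generated by $C$ elements. Moreover, $V$ has a $G$--invariant series of length at most $C$, and a subgroup of index at most $C$ in $G$ acts trivially on all the factors of this series.}

\medskip

Indeed, $\diam(\widetilde M/G)\leq\diam(\widetilde M/GH)+10r\leq12lr$. Put $G_1=(\Gamma_1\cap G)H_2$. The finite group $G/G_1$ acts freely on the closed manifold $\widetilde M/G_1$, and it contains $V$ as a normal subgroup. Proposition~\ref{abelian} therefore applies. The required subgroup of $G$ is the kernel of its action on the generating sets given by the proposition. We will use $(\ast)$ only for values of $l$ bounded in terms of $n$, independently of $r$, and this fixes the choice of $r$.

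\medskip

\noindent{\em Generators.} Let $P$ be a Sylow subgroup of $H$, and let $G$ be its normalizer in $\Gamma_0$. The Frattini argument gives $GH=\Gamma_0$. We apply $(\ast)$ to $P/\Fr(P)$, where $\Fr$ denotes the Frattini subgroup, and we find that $P$ is generated by $C$ elements. By (B), the same holds for $H$, hence for $\Gamma_0$ and for $\Gamma$. This proves (i).

\medskip

\noindent{\em Chief factors.} Take a maximal chain of normal subgroups of $\Gamma_0$ from $1$ to $H$, and let $H_1/H_2$ be one of its factors. We claim that its centralizer has index at most $C$ in $\Gamma_0$. If the factor is abelian, this follows from $(\ast)$ with $G=\Gamma_0$, because the series must have length one.

Otherwise $H_1/H_2\cong S^k$ for a nonabelian finite simple group $S$, and it is enough to bound $k$ and $|S|$. Let $p$ be a prime dividing $|S|$, and let $Q$ be a Sylow $p$--subgroup of $S$. Let $G$ be the normalizer in $\Gamma_0$ of the preimage of $Q^k$ in $H_1$. Again $GH=\Gamma_0$, so $(\ast)$ applies to $V=(Q/\Fr(Q))^k$. Thus $k\leq C$, and $Q$ is generated by $C$ elements. Automorphisms of $V$ that act trivially on the factors of a series form a $p$--group. Hence every element of order prime to $p$ in the normalizer $N_S(Q)$ acts on $Q/\Fr(Q)$ with order at most $C$. By Burnside's theorem on coprime automorphisms, it acts on $Q$ with the same order.

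We now use the classification of finite simple groups, disregarding finitely many groups. Suppose that $S$ is alternating of degree $d$, and choose a prime $p$ with $d/2<p\leq d$. Then $Q$ has order $p$, and $N_S(Q)$ induces on it a cyclic group of order at least $(p-1)/2$. So $d\leq C$. Suppose instead that $S$ is of Lie type, of (twisted) rank $b$ over the field with $p^a$ elements. Take for $Q$ the unipotent radical of a Borel subgroup (see~\cite{Car}). It maps onto the product of the Frattini quotients of the $b$ fundamental root subgroups, each of which has order at least $p^a$. So $ab\leq C$. If $p\geq5$, the diagonal torus of a root subgroup of type $SL_2(p)$ or $PSL_2(p)$ normalizes $Q$ and acts on it with order at least $(p-1)/2$. So $p\leq C$. In all cases $|S|\leq C$, and the claim is proved.

\medskip

\noindent{\em Nilpotency.} Let $\Gamma_2$ be the intersection of all the subgroups of $\Gamma_0$ whose index is at most the bound just obtained. Since $\Gamma_0$ is generated by $C$ elements, it has boundedly many such subgroups, and so $[\Gamma_0:\Gamma_2]\leq C$. The lower central series of $\Gamma_2$ enters $H$, and $\Gamma_2$ centralizes every factor of the chain above. Hence $\Gamma_2$ is nilpotent.

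It remains to bound the class. Let $V$ be maximal among the abelian normal subgroups of $\Gamma_2$ contained in $H$, and let $V'$ be its centralizer in $H\cap\Gamma_2$. Then $V'=V$. Otherwise $V'/V$ would meet the center of the nilpotent group $\Gamma_2/V$ nontrivially, and $V$ would not be maximal. By $(\ast)$ with $G=\Gamma_2$, there is a subgroup $\Gamma_3$ of index at most $C$ in $\Gamma_2$ that acts trivially on the factors of an invariant series $1=U_0<\dots<U_k=V$, where $k\leq C$.

Let $\gamma_i(\Gamma_3)$ denote the lower central series of $\Gamma_3$. The three subgroups lemma gives $[U_j,\gamma_i(\Gamma_3)]\subset U_{j-i}$, where $U_j=1$ for $j\leq0$. So for $i=k+C_0+1$ the group $\gamma_i(\Gamma_3)$ centralizes $V$. It also lies in $H$, and hence it lies in $V$. Therefore $\gamma_{i+k}(\Gamma_3)=1$. Since $[\Gamma:\Gamma_3]\leq C$, this proves (ii).
\qed

\begin{proof}[Proof of Corollary~\ref{cor}]
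In each case $\Ric_f\geq0$ on $M$ for some $f$. In case (a) this is clear from~\eqref{qem}. In case (b), write the warping function as $e^{-f/m}$, where $m$ is the dimension of the fiber. The horizontal part of the Ricci tensor is then $\Ric_f-\frac1m\,df\otimes df$. In case (c), take for $e^{-f}$ the volume of the orbits. Horizontal transport between orbits is equivariant, so it preserves their volume measures up to constant factors, and $\Ric_f\geq0$ by~\cite[Theorem 2]{Lott}.

For $n\geq4$, every finite group is the fundamental group of a manifold obtained from a connected sum of copies of $\mathbb S^1\times\mathbb S^{n-1}$ by surgeries along circles. Such a manifold has a metric of positive scalar curvature~\cite{GL}. For large $d$, the group $(\mathbb Z/2)^d$ violates (i) and the alternating group of degree $d$ violates (ii).
\end{proof}

\begin{rem}\label{local}
Unlike the results of~\cite{KW}, Theorem~\ref{main} has no local version valid at every point. Let $(N^{n-1},g_N)$ be a closed hyperbolic manifold, with $n\geq3$. On $(-2,2)\times N$ take
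$$
g=dr^2+\delta^2e^{2r}g_N,\qquad f=ae^r\,.
$$
Then $\nabla^2f=ae^rg$, so for every $\delta>0$ we have $\Ric_f\geq0$ once $a$ is large. The unit ball around a point of $\{0\}\times N$ is relatively compact. Yet the loops of length $O(\delta)$ at that point generate $\pi_1(N)$, which is not virtually nilpotent. This is why the estimates above are averaged with respect to the weighted measure.
\end{rem}

For constant $f$, Kapovitch and Wilking also obtain a nilpotent basis of length at most $n$, whereas our argument bounds the class only by $C(n)$. We have also treated closed manifolds only. A complete manifold with $\Ric_f\geq\lambda g$ and $\lambda>0$ has finite weighted volume and finite fundamental group (see~\cite{WW,Wyl}), and we expect conclusions (i) and (ii) to hold in that case as well.

\end{document}
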